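\documentclass[10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\newcounter{theo}[section]
\renewcommand{\thetheo}{\thesection.\arabic{theo}}
\numberwithin{equation}{section}
\newcommand{\para}[1]{\par\medskip\refstepcounter{subsection}\noindent\textbf{\thesubsection. #1}\ }
\newenvironment{stmt}[1]{\par\medskip\refstepcounter{theo}\noindent\textbf{#1 \thetheo.} --- \itshape}{\par\medskip}
\newenvironment{proof}{\par\noindent\textbf{Proof.} --- }{\hfill$\square$\par\medskip}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
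\newcommand{\oc}{\mathcal{O}}
\newcommand{\ac}{\mathcal{A}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\fc}{\mathcal{F}}
\newcommand{\gc}{\mathcal{G}}
\newcommand{\mc}{\mathcal{M}}
\newcommand{\kb}{\bar k}
\newcommand{\eps}{\varepsilon}

\title{Counting one-dimensional sheaves on Calabi--Yau threefolds\\
$\chi$-independence without vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Hodge--Deligne polynomial of the moduli space of stable one-dimensional sheaves on a Calabi--Yau threefold depends neither on the polarization nor on the Euler characteristic $\chi$ of the sheaves, as long as $\chi$ is prime to the degree. The threefold and the curve class are arbitrary. The statement concerns the ordinary cohomology of these singular spaces, with no Behrend function and no vanishing cycles.

It follows from an equality of point counts over finite fields of large characteristic, valid for each support cycle separately. When strictly semistable sheaves exist, we show that Joyce's logarithmic count depends only on the greatest common divisor of $\chi$ and the cycle. For reduced cycles no condition on the canonical bundle or on the characteristic is needed. Thus all fine compactified Jacobians of a reduced space curve have the same number of points. This fails in embedding dimension four.
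\end{abstract}

\tableofcontents

\section{Introduction}

\para{} Invariants which count one-dimensional sheaves $F$ on a Calabi--Yau threefold are expected to be essentially independent of $\chi(F)$. The usual forms of this expectation are the multiple cover formula (\cite{JS}, Conjecture 6.20) and Toda's conjecture \cite{TodaGV}. Both correct for the singularities of the moduli spaces, by the Behrend function or by vanishing cycles.

This article has two aims. The first is to prove $\chi$-independence for the point counts and Hodge--Deligne polynomials of the moduli spaces of stable sheaves themselves, on every Calabi--Yau threefold. The second is to find what remains true in the presence of strictly semistable sheaves, where the uncorrected multiple cover formula is known to be false (\cite{TodaII}, \S4.5).

\para{} We begin with the simplest case. Let $X$ be a smooth complex projective threefold with trivial canonical bundle, $\beta$ a numerical class of curves, $H$ an ample divisor and $n$ an integer prime to $H\cdot\beta$. The $H$-stable one-dimensional sheaves of class $\beta$ with $\chi(F)=n$ form a projective scheme $M_H(\beta,n)$. It is in general singular and reducible. We write $E(M)\in\ZZ[x,y]$ for the Hodge--Deligne polynomial of a complex scheme $M$ of finite type.

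\begin{stmt}{Theorem}\label{thm:intro}
The polynomial $E(M_H(\beta,n))$ depends only on $X$ and $\beta$. In particular, the non-emptiness, the dimension, the number of irreducible components of maximal dimension and the topological Euler characteristic of $M_H(\beta,n)$ do not depend on $H$ and $n$.
\end{stmt}

Such statements were known in several cases where the moduli spaces are smooth. For Higgs bundles they are due to Groechenig, Wyss and Ziegler \cite{GWZ} and to Mellit \cite{Mellit}. For del Pezzo surfaces see Maulik and Shen \cite{MS} and Carocci, Orecchia and Wyss \cite{COW}. On a general Calabi--Yau threefold, Joyce's wall-crossing formula \cite{Joyce} shows that the topological Euler characteristic is independent of $H$, for fixed $n$. With vanishing cycles, $\chi$-independence has also been proved for local curves \cite{KK} and for local symplectic surfaces \cite{DHKSV}.

\para{} The theorem comes from a more precise one over a finite field $k$ with $q$ elements. Let $\gamma=\sum m_iC_i$ be an effective one-cycle of degree $d$, defined over $k$, on a smooth threefold $X\subset\PP^N_k$. A stability condition is a family $\xi=(\xi_i)$ of rational numbers such that $n=\sum m_i\xi_i$ is an integer. Following Joyce, we put
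$$
J^\xi(\gamma)=(q-1)\sum_F\frac{\eps(F)}{|\Aut F|}.
$$
Here $F$ runs over the $\xi$-semistable sheaves with cycle $\gamma$ and $\chi(F)=n$. The weight $\eps(F)$ is the sum of $(-1)^{l-1}/l$ over the filtrations of $F$ by semistable sheaves of the same slope, $l$ being the length of the filtration. When $\xi$ is in general position, $J^\xi(\gamma)$ is just the number of stable sheaves. Let $\dv(\gamma)$ be the divisibility of $\gamma$ (\S\ref{S:cycles}). It is the gcd of the $m_i$ if the $C_i$ are defined over $k$.

\begin{stmt}{Theorem}\label{thm:intro2}
Suppose either that $\omega_X$ is trivial and $\operatorname{char}k>d(d-1)/2$, or that $\gamma$ is reduced. Then $J^\xi(\gamma)$ depends on $\xi$ only through $\gcd(n,\dv(\gamma))$.
\end{stmt}

The complex form of this result (Theorem \ref{thm:complex}) shows that the Euler characteristic versions of the generalized Donaldson--Thomas invariants, studied in \cite{TodaSurvey} and \cite{TodaII}, depend on $n$ only through this gcd. So this consequence of the multiple cover formula survives without the Behrend function, although the formula does not. For local K3 surfaces see Maulik and Thomas \cite{MT}.

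For reduced cycles we obtain the following.

\begin{stmt}{Corollary}\label{cor:jac}
Let $C$ be a reduced connected projective curve in a smooth quasi-projective threefold. Over a finite field, the fine compactified Jacobians of $C$ attached to general polarizations, of any degree, all have the same number of points. Over $\CC$, they all have the same Hodge--Deligne polynomial.
\end{stmt}

For spectral curves, the independence of the number of points from $\xi$ was proved by Chaudouard and Laumon \cite{CL}. For curves with planar singularities, Migliorini, Shende and Viviani \cite{MSV} proved that the Betti numbers are independent of the polarization. The corollary allows all singularities of embedding dimension three, and it is false in embedding dimension four (\S\ref{S:examples}).

\para{} The proof has three steps. A generic projection to the plane first identifies our sheaves with the zeros of a one-form on a smooth stack of Higgs bundles on $\PP^1$. This form comes from the Hitchin base. For local curves, a description of this kind is due to Kinjo and Masuda \cite{KM} and is used in \cite{KK}. Next, the number of zeros of a one-form is a character sum over tangent vectors, hence an integral over $k[[t]]$-points. Finally, such an integral only sees line bundles on smooth spectral curves over $k((t))$. This last step is the method of \cite{GWZ} and \cite{COW}. We combine it with Langton's semistable reduction \cite{Langton} and with the fact that the weights $\eps$ of the semistable models of a line bundle add up to $1$.

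We prove nothing about vanishing cycles. Nor do we claim that individual Betti numbers are independent of $n$: the cohomology of $M_H(\beta,n)$ need not be pure.

\para{} Section \ref{sec:stab} contains the definitions and the main theorem (Theorem \ref{thm:main}), of which Theorem \ref{thm:intro2} is a special case. The projection to the plane is studied in Section \ref{sec:proj}, and the stack of Higgs bundles in Section \ref{sec:higgs}. Section \ref{sec:models} deals with semistable models. In Section \ref{sec:count} we express $J^\xi(\gamma)$ as an integral over the Hitchin base and deduce the main theorem. Section \ref{sec:complex} treats the complex case and gives examples.

\section{$\xi$-semistable sheaves}\label{sec:stab}

\para{Cycles. ---}\label{S:cycles} Let $k$ be a perfect field with algebraic closure $\kb$, and let $X\subset\PP^N_k$ be smooth and locally closed. Let $\gamma=\sum m_iC_i$ be a non-zero Galois-invariant cycle, where the $C_i\subset X_{\kb}$ are distinct projective integral curves and $m_i\geq1$. Let $e_i$ be the number of Galois conjugates of $C_i$, and put
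$$
\dv(\gamma)=\gcd_i\,(m_ie_i),\qquad d=\sum_i m_i\deg C_i.
$$
Let $C\subset X$ be the reduced support of $\gamma$. Let $\mathfrak m_i$ be the maximal ideal of the local ring of $X_{\kb}$ at the generic point of $C_i$. We denote by $\Gamma'\subset\Gamma$ the subschemes of $X$ supported in $C$, without embedded or isolated points, whose ideals at these generic points are
$$
\mathfrak m_i^{m_i-1}\ \text{ for }\Gamma',\qquad \mathfrak m_i^{m_i}\ \text{ for }\Gamma.
$$
Thus $\Gamma'$ is empty if $\gamma$ is reduced.

Sheaves are coherent. A sheaf $F$ supported in $C$ has a cycle $[F]=\sum m_i(F)C_i$, where $m_i(F)$ is its length at the generic point of $C_i$. It is \emph{pure} if it has no non-zero subsheaf of finite length. A pure sheaf with cycle $\gamma$ is an $\oc_\Gamma$-module, since this is true at the generic points.

\para{Semistability. ---} We parametrize stability by weights on the components, as in Esteves \cite{Esteves} and Chaudouard--Laumon \cite{CL}. A \emph{parameter} is a family $\xi=(\xi_i)$ of rational numbers, constant on Galois orbits, such that $|\xi|=\sum m_i\xi_i$ is an integer. For $F$ supported in $C$, put
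$$
\theta(F)=\chi(F)-\sum_i m_i(F)\xi_i.
$$
This is additive in exact sequences. We call $F$ \emph{$\xi$-semistable} if $\theta(F)=0$ and $\theta(F')\leq0$ for all $F'\subset F$. Such a sheaf is pure. If $[F]=\gamma$, it satisfies $\chi(F)=|\xi|$. Slope semistability for an ample divisor $H$, with $\chi(F)=n$, is the case $\xi_i=n(H\cdot C_i)/(H\cdot\gamma)$.

For any $F$, the function $\theta$ has a maximum $I(F)\geq0$ on the subsheaves of $F$. The subsheaves which attain it will be called \emph{extremal}. Since $\theta(F_1+F_2)+\theta(F_1\cap F_2)=\theta(F_1)+\theta(F_2)$, there is a largest extremal subsheaf. By Galois descent, semistability over $k$ and over $\kb$ are therefore equivalent.

\begin{stmt}{Lemma}\label{lem:hom}
Let $j>0$. If $F$ is $\xi$-semistable, then $\Hom(F,F(-j))=0$. If $F$ is arbitrary and $F'\subset F$ is extremal, then $\Hom(F',(F/F')(-j))=0$.
\end{stmt}

\begin{proof}
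In both cases we consider a map $F_1\to F_2(-j)$, where $\theta\geq0$ on the quotients of $F_1$ and $\theta\leq0$ on the subsheaves of $F_2$. Its image $T$ satisfies $\theta(T)\geq0$ and $\theta(T)+j\deg[T]=\theta(T(j))\leq0$. So $[T]=0$ and $\theta(T)=0$, that is, $T=0$.
\end{proof}

\para{The count. ---} Suppose that $k$ is finite, with $q$ elements and characteristic $p$. For a $\xi$-semistable sheaf $F$ with cycle $\gamma$, put
$$
\eps(F)=\sum_{0=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_l=F}\frac{(-1)^{l-1}}{l},
$$
where the $F_j$ are subsheaves defined over $k$ with $\theta(F_j)=0$. This is Joyce's logarithm \cite{Joyce} of the characteristic function of semistable sheaves in the Hall algebra. Put
$$
J^\xi(\gamma)=(q-1)\sum_F\frac{\eps(F)}{|\Aut F|},
$$
the sum being over the isomorphism classes of $\xi$-semistable sheaves on $X$ with cycle $\gamma$. These sums are finite by \S\ref{S:finite} below.

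We say that $\xi$ is \emph{in general position} if $\sum n_i\xi_i\notin\ZZ$ for every cycle $0<\sum n_iC_i<\gamma$ on $X_{\kb}$. Semistable sheaves are then geometrically stable, so that $\eps(F)=1$ and $\Aut F=k^\times$. As the Brauer group of $k$ vanishes, $J^\xi(\gamma)$ is the number of $k$-points of their moduli space. Moreover
\begin{equation}\label{eq:general}
\gcd(|\xi|,\dv(\gamma))=1.
\end{equation}
Indeed, suppose that a prime $\ell$ divides both numbers. There is a subcycle with total multiplicity $m_ie_i/\ell$ on the orbit of each $C_i$, and for this subcycle $\sum n_i\xi_i=|\xi|/\ell$ is an integer.

\para{The main theorem. ---} If $X$ has dimension three, then
$$
\deg\Gamma'=\sum_i\binom{m_i}{2}\deg C_i\leq\binom d2.
$$

\begin{stmt}{Theorem}\label{thm:main}
Let $k$ be finite of characteristic $p$, and let $X$ be of dimension three. Suppose that $\omega_X|_{\Gamma'}$ is trivial and that $p>\deg\Gamma'$. If two parameters $\xi$ and $\xi'$ satisfy
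$$
\gcd(|\xi|,\dv(\gamma))=\gcd(|\xi'|,\dv(\gamma)),
$$
then $J^\xi(\gamma)=J^{\xi'}(\gamma)$.
\end{stmt}

The proof is completed in \S\ref{S:end}. The theorem contains Theorem \ref{thm:intro2}. For a reduced curve and $\xi$ in general position, the moduli space is by definition a fine compactified Jacobian (\cite{Esteves}, \cite{MRV}). So by (\ref{eq:general}) the theorem also gives Corollary \ref{cor:jac} over finite fields.

\para{Extension of the base field. ---}\label{S:finite} Twisting by $\oc(j)$ replaces $\xi_i$ by $\xi_i+j\deg C_i$. For large $j$ the new parameter is the multidegree of an ample $\mathbb Q$-line bundle on $\Gamma$, and our condition becomes ordinary semistability of slope $1$ on $\Gamma$. The cycle of a sheaf $F$ on $\Gamma$ is locally constant in flat families, since it is determined by the numbers $\chi(F\otimes L)$ for $L\in\Pic(\Gamma_{\kb})$.

Let $\fc_l$ be the stack of chains $F_1\subsetneq\dots\subsetneq F_l=F$ as above. By boundedness and openness of semistability \cite{Langer}, we have
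\begin{equation}\label{eq:chains}
\fc_l=[Z_l/\GL_M],
\end{equation}
where $Z_l$ is a locally closed subscheme, of finite type, of a flag Quot scheme. It is empty for $l>d$.

Let $k_r$ be the extension of degree $r$ of the finite field $k$.

\begin{stmt}{Lemma}\label{lem:large}
It suffices to prove Theorem \ref{thm:main} after base change to $k_r$, for all sufficiently large $r$.
\end{stmt}

\begin{proof}
The divisibility of $\gamma$ over $k_r$ divides its divisibility over $k$, so the hypotheses persist. Over $k_r$, the count equals
$$
\frac{q^r-1}{|\GL_M(k_r)|}\sum_l\frac{(-1)^{l-1}}{l}\,|Z_l(k_r)|.
$$
Take the difference of the counts for $\xi$ and $\xi'$, and clear the denominators. By the rationality of zeta functions we obtain a finite sum $\sum c_j\alpha_j^r$ with distinct non-zero $\alpha_j$. If it vanishes for all large $r$, then all $c_j$ vanish.
\end{proof}

From now until the end of Section \ref{sec:count}, the hypotheses of Theorem \ref{thm:main} on $k$, $X$ and $\gamma$ are in force.

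\section{Projection to the plane}\label{sec:proj}

\para{Choice of a projection. ---} Let $S=\PP^2-\{(0:0:1)\}$. The projection $\rho:S\to\PP^1$ identifies $S$ with the total space of $\oc(1)$, and $\omega_S=\oc_S(-3)$. Three linear forms on $\PP^N$ define a rational map $\pi:X\dashrightarrow\PP^2$. For a general triple over $\kb$:
\begin{enumerate}
\item $\pi$ is defined along $C$ and maps $C$ into $S$;
\item $\pi$ is smooth at every point of $C$;
\item $\pi$ maps $C$ birationally onto its image.
\end{enumerate}
Indeed, at a given point $x\in C$, conditions 1 and 2 fail in codimension two. For condition 2, this is because the three forms must be independent in the four-dimensional space $\oc_X(1)/\mathfrak m_x^2\oc_X(1)$. For condition 3, fix a smooth point $x_i$ of $C$ on each $C_i$. It suffices that $\pi|_C$ be unramified at $x_i$ and separate $x_i$ from every other point $x\in C$. For given $x$, this again fails in codimension two.

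A non-empty open subset of an affine space has $k_r$-points for all large $r$. By Lemma \ref{lem:large} we may therefore assume that $\pi$ is defined over $k$ and that
\begin{equation}\label{eq:q}
q>(\deg\Gamma)^2.
\end{equation}
We shrink $X$ around $C$ so that $\pi:X\to S$ is a smooth morphism.

Let $D=\pi_*\gamma=\sum m_iD_i$. This is a plane curve of degree $d$. Its components correspond to those of $\gamma$, so $\xi$ is also a parameter for $D$. The restriction of $\pi$ to $\Gamma$ is finite. Hence $\pi_*$ is exact on $\oc_\Gamma$-modules, and it preserves purity, the lengths $m_i$ and the function $\theta$. Put
$$
\ac=\pi_*\oc_\Gamma,\qquad\ac'=\pi_*\oc_{\Gamma'}.
$$
As $\pi$ is smooth, an equation $f$ of $D_i$ lies in $\mathfrak m_i-\mathfrak m_i^2$. So the image of $\oc_S$ in $\ac$ is $\oc_D$. The maps $\rho\pi$ from $\Gamma$ and $\Gamma'$ to $\PP^1$ are finite and flat. So the fibres of $\ac$ and $\ac'$ have dimension at most $\deg\Gamma$ and $\deg\Gamma'$ respectively.

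\para{A coordinate along the fibres. ---} The next lemma is the only place where we use the hypotheses on $\omega_X$ and $p$.

\begin{stmt}{Lemma}\label{lem:coord}
There are open subsets $S_\alpha\subset S$ covering $D$ and sections $y_\alpha$ of $\ac\otimes\omega_S$ over $S_\alpha$ such that:
\begin{enumerate}
\item in any local trivialization of $\omega_S$, the section $y_\alpha$ generates the $\oc_S$-algebra $\ac$;
\item $c_{\alpha\beta}=y_\alpha-y_\beta$ is a section of $\oc_D\otimes\omega_S$.
\end{enumerate}
\end{stmt}

\begin{proof}
The relative differential maps the ideal of $\Gamma$ into $I_{\Gamma'}\Omega^1_{X/S}$, as one checks at the generic points. We have $\Omega^1_{X/S}\otimes\pi^*\omega_S=\omega_X$. So a trivialization of $\omega_X|_{\Gamma'}$ turns the relative differential into an $\oc_S$-linear map
$$
\partial:\ac\otimes\omega_S\longrightarrow\ac'.
$$

Let $s\in D$ be a closed point, and trivialize $\omega_S$ near $s$. We claim that the $\oc_{S,s}$-algebra $\ac_s$ has a generator $y$ with $\partial y=1$.

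We first prove this after base change to the completed local ring $\hat\oc$ of $S_{\kb}$ at a point $\bar s$ above $s$. The algebra becomes the product of the completed local rings of $\Gamma_{\kb}$ at the points $x$ above $\bar s$. The completed local ring of $X_{\kb}$ at $x$ is of the form $\hat\oc[[w]]$. If $x\notin\Gamma'$, take $y_x=w$. If $x\in\Gamma'$, then $\partial w$ is a unit in the completed local ring of $\Gamma'_{\kb}$ at $x$. By Nakayama's lemma, its inverse is a polynomial in $w$ of degree $<\deg\Gamma'$, with coefficients in $\hat\oc$ and invertible constant term. Since $p>\deg\Gamma'$, we can integrate this polynomial term by term. Let $y_x$ be the primitive without constant term. Then $\partial y_x=1$. In both cases $y_x$ is a unit times $w$, so it generates the factor at $x$. Adding distinct constants of $\kb$ to the $y_x$, we obtain a generator of the product with $\partial y=1$.

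By faithful flatness, $\partial y=1$ has solutions in $\ac_s$. Their images form an affine subspace $W$ of the algebra $\ac\otimes k(s)$. As $\ker\partial$ commutes with flat base change, $W_{\kb}$ is the image of the set of solutions over $\hat\oc$. Let $e\leq\deg\Gamma$ be the dimension of $\ac\otimes k(s)$. The generators of this algebra are the elements $y$ with $\det(1,y,\dots,y^{e-1})\neq0$. This determinant is a polynomial of degree $e(e-1)/2<q$, by (\ref{eq:q}), and it is non-zero on $W_{\kb}$. So it is non-zero at some point of $W$. The claim follows by Nakayama's lemma.

Let $\Sigma\subset D$ be a finite set outside which $D_{\rm red}$ is smooth and $C\to D_{\rm red}$ is an isomorphism. Outside $\Sigma$ we have
\begin{equation}\label{eq:ker}
\ker\partial=\oc_D\otimes\omega_S.
\end{equation}
Indeed, at a geometric point of $C_i$ not above $\Sigma$ there are formal coordinates $z,f,w$ such that $\pi=(z,f)$ and $C$ is given by $f=w=0$. Up to a unit, $\partial$ is
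$$
\partial/\partial w:\ \kb[[z,f,w]]/(f,w)^{m_i}\longrightarrow\kb[[z,f,w]]/(f,w)^{m_i-1}.
$$
Its kernel is $\kb[[z,f]]/(f^{m_i})$, because $p>\deg\Gamma'\geq m_i-1$.

For each $s$, extend the generator given by the claim to a neighbourhood of $s$ on which it is still a generator with $\partial y=1$, and which contains no point of $\Sigma-\{s\}$. The intersection of two of these neighbourhoods avoids $\Sigma$. So assertion 2 follows from (\ref{eq:ker}).
\end{proof}

\para{Sheaves on $X$ and sheaves on $S$. ---} Let
$$
c\in H^1(D,\omega_S|_D)
$$
be the class of the cocycle $(c_{\alpha\beta})$. It does not depend on $\xi$. A pure sheaf $G$ on $S$ with cycle $D$ is an $\oc_D$-module. We write $c(G)$ for the image of $c$ in $H^1(S,\mathcal{H}om(G,G\otimes\omega_S))$. It vanishes if and only if there are maps $u_\alpha:G\to G\otimes\omega_S$ over $S_\alpha$ with
\begin{equation}\label{eq:u}
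u_\alpha-u_\beta=c_{\alpha\beta}\cdot\mathrm{id}.
\end{equation}

\begin{stmt}{Lemma}\label{lem:equiv}
The functor $F\mapsto(\pi_*F,(y_\alpha))$ is an equivalence between pure sheaves on $X$ with cycle $\gamma$ and pairs $(G,(u_\alpha))$, where $G$ is pure with cycle $D$ and $(u_\alpha)$ satisfies (\ref{eq:u}).
\end{stmt}

\begin{proof}
The functor is fully faithful because $y_\alpha$ generates $\ac$. Let $(G,(u_\alpha))$ be given. We show that $u_\alpha$ satisfies all polynomial relations over $\oc_S$ satisfied by $y_\alpha$. This gives $\ac$-module structures on $G$ over the $S_\alpha$, which glue by (\ref{eq:u}), and so proves the lemma.

We may work over $\kb$. As $G$ is pure, it suffices to treat the generic point $\eta$ of each $D_i$. Trivialize $\omega_S$ at $\eta$, and drop the index $\alpha$. Let $f$ be a uniformizer of $\oc_{S,\eta}$. As $C_i\to D_i$ is birational, some $b\in\oc_{S,\eta}$ agrees with $y$ on $C_i$. The surjection $\oc_{S,\eta}[T]\to\ac_\eta$, $T\mapsto y$, kills the ideal $(f,T-b)^{m_i}$. This ideal is the whole kernel, since both quotients have length $\binom{m_i+1}{2}$. Now $G_\eta$ has length $m_i$, and a product of $m_i$ commuting nilpotent endomorphisms of such a module is zero. So it suffices to show that $u-b$ is nilpotent on $G_\eta/fG_\eta$.

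Let $\tilde C_i$ be the normalization of $C_i$, with its map $\nu:\tilde C_i\to S$. Let $V$ be the quotient of $\nu^*G$ by its torsion. Its generic fibre is $G_\eta/fG_\eta$. The maps $u_\alpha-y_\alpha|_{\tilde C_i}$ glue to a map $V\to V\otimes\nu^*\omega_S$. The non-leading coefficients of its characteristic polynomial are sections of line bundles of negative degree. They vanish, so the map is nilpotent.
\end{proof}

\begin{stmt}{Proposition}\label{prop:plane}
For every parameter $\xi$,
$$
J^\xi(\gamma)=(q-1)\sum_{G}\frac{\eps(G)}{|\Aut G|},
$$
where $G$ runs over the $\xi$-semistable sheaves on $S$ with cycle $D$ and $c(G)=0$.
\end{stmt}

\begin{proof}
Let $F$ correspond to $(G,(u_\alpha))$, and let $G'\subset G$ be extremal. The $u_\alpha$ induce a global map $G'\to(G/G')\otimes\omega_S$, which vanishes by Lemma \ref{lem:hom}. So $G'$ is the direct image of a subsheaf of $F$. Hence $I(F)=I(G)$, and $F$ is semistable if and only if $G$ is. In that case the two sheaves have the same subsheaves with $\theta=0$, so $\eps(F)=\eps(G)$.

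If $G$ is semistable, then $\Hom(G,G\otimes\omega_S)=0$ by Lemma \ref{lem:hom}. So the family $(u_\alpha)$ is unique if it exists, and all automorphisms of $G$ preserve it. We conclude by Lemma \ref{lem:equiv}.
\end{proof}

\section{Higgs bundles on the projective line}\label{sec:higgs}

\para{The Hitchin morphism. ---} By the spectral correspondence \cite{BNR}, a pure one-dimensional sheaf $G$ on $S$, with proper support and cycle of degree $d$, is the same as a pair $(V,\phi)$. Here $V=\rho_*G$ is a vector bundle of rank $d$ on $\PP^1$ and $\phi:V\to V(1)$. Let
$$
B=\bigoplus_{i=1}^dH^0(\PP^1,\oc(i)),
$$
viewed as an affine space. A point $a\in B$ defines a polynomial $Q_a(T)=T^d+a_1T^{d-1}+\dots+a_d$ and a spectral curve $Y_a\subset S$. This is a plane curve of degree $d$ and arithmetic genus $g=(d-1)(d-2)/2$, and
\begin{equation}\label{eq:push}
\rho_*\oc_{Y_a}=\bigoplus_{i=0}^{d-1}\oc(-i)\,T^i.
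\end{equation}
Let $h(G)\in B$ be the characteristic polynomial of $\phi$. The cycle of $G$ is $Y_{h(G)}$. Let $a_0\in B(k)$ be the point with $Y_{a_0}=D$. Let $B^{\rm sm}\subset B^{\rm red}\subset B$ be the dense open subsets where $Y_a$ is smooth, respectively geometrically reduced.

The deformations of $G$ are governed by the complex
$$
\cc=\big[\End V\xrightarrow{[\phi,\,\cdot\,]}(\End V)(1)\big]
$$
in degrees $0$ and $1$ (see \cite{BR}). We have $\HH^0(\cc(j))=\Hom(G,G(j))$. By Serre duality and the trace pairing,
\begin{equation}\label{eq:serre}
\HH^i(\cc(j))^*=\HH^{2-i}(\cc(-3-j)).
\end{equation}

Let $\mc$ be the open substack of the stack of pairs $(V,\phi)$ defined by $\Hom(G,G(-1))=0$. On $\mc$ we also have $\Hom(G,G(-3))=0$, hence $\HH^2(\cc)=0$. So $\mc$ is smooth, of dimension $-\chi(\cc)=d^2$. It contains the $\xi$-semistable sheaves with cycle $D$, by Lemma \ref{lem:hom}. It contains all line bundles on spectral curves, by (\ref{eq:push}). Let $\mc_n$ be the part of $\mc$ where $\chi(G)=n$.

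\para{The class $c$ as a one-form. ---}

\begin{stmt}{Proposition}\label{prop:form}
There is a $k$-linear form $\lambda$ on $B$ with the following property. A pure sheaf $G$ with cycle $D$ satisfies $c(G)=0$ if and only if $\lambda\circ dh$ vanishes on its tangent space $\HH^1(\cc)$.
\end{stmt}

\begin{proof}
By (\ref{eq:push}), write $c=\sum_{i<d}c_iT^i$ with $c_i\in H^1(\PP^1,\oc(-3-i))$. The sheaf $\rho_*\mathcal{H}om(G,G\otimes\omega_S)$ is $\mathcal H^0(\cc(-3))$, so its $H^1$ injects into $\HH^1(\cc(-3))$. By (\ref{eq:serre}), $c(G)$ vanishes if and only if it is orthogonal to $\HH^1(\cc)$.

Use \v Cech cochains for the standard cover of $\PP^1$. The class $c(G)$ is represented by the $1$-cochain $\sum c_i\phi^i$ of $(\End V)(-3)$, together with the zero $0$-cochain of $(\End V)(-2)$. A class $v\in\HH^1(\cc)$ is represented by a $1$-cochain $e$ of $\End V$ and local variations $\dot\phi_0,\dot\phi_1$ of $\phi$, with $\dot\phi_1-\dot\phi_0=[\phi,e]$. The sections $\Tr(\phi^i\dot\phi_0)$ and $\Tr(\phi^i\dot\phi_1)$ glue to a section $s_i$ of $\oc(i+1)$. Up to sign, the pairing of $c(G)$ with $v$ is
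\begin{equation}\label{eq:pair}
\sum_{i<d}c_is_i\ \in H^1(\PP^1,\oc(-2))=k.
\end{equation}
Let $\dot a=dh(v)$. The formula for the logarithmic derivative of a determinant gives
$$
\sum_{i\geq0}s_iT^{-i-1}=\Tr\big((T-\phi)^{-1}\dot\phi_0\big)=-\frac{\dot a_1T^{d-1}+\dots+\dot a_d}{Q_{a_0}(T)}.
$$
So each $s_i$ is a linear function of $\dot a$ which depends only on $a_0$. We define $\lambda(\dot a)$ by (\ref{eq:pair}).
\end{proof}

\para{Density of smooth spectral curves. ---}

\begin{stmt}{Lemma}\label{lem:dense}
The open substack $h^{-1}(B^{\rm sm})$ is dense in $\mc$.
\end{stmt}

\begin{proof}
We work over $\kb$, and we may assume $d\geq2$. Fix a point of $\PP^1$ with local coordinate $z$, and put $A=\kb[z]/(z^2)$. Restriction of $(V,\phi)$ to $\operatorname{Spec}A$ defines a morphism $\mc\to[\mathfrak{gl}_d(A)/\GL_d(A)]$. It is smooth, because the obstruction space $\HH^2(\cc(-2))$ is dual to $\Hom(G,G(-1))=0$.

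The existence of a singular point of the spectral curve above $z=0$ is a closed condition on $\phi_0+z\phi_1\in\mathfrak{gl}_d(A)$. It implies that $\phi_0$ has a multiple eigenvalue, and the latter condition defines an irreducible hypersurface. The two conditions differ: consider the direct sum of $\left(\begin{smallmatrix}0&1\\z&0\end{smallmatrix}\right)$ and of distinct non-zero scalars. So the locus in $\mc$ where the curve is singular above a given point has codimension at least two. As the point varies in $\PP^1$, these loci sweep out a subset of codimension at least one.
\end{proof}

\para{Volume forms. ---} Let $P\to B^{\rm red}$ be the relative Picard space of the spectral curves. Let $P_n$ be the part of $P$ where the Euler characteristic is $n$. The morphism $P_n\to B^{\rm red}$ is smooth and surjective. Over $B^{\rm sm}$ it is proper with geometrically connected fibres.

By (\ref{eq:push}), the relative tangent bundle of $P$ is constant, with fibre $\bigoplus_{i=0}^{d-1}H^1(\PP^1,\oc(-i))$. A basis of this space gives a relative volume form $\omega_{P/B}$ on the whole of $P$, invariant under translations. Let $da$ be the volume form on $B$ given by a basis of $B$.

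The line bundles on reduced spectral curves form an open substack of $\mc_n$. It is a $\mathbb G_m$-gerbe over $P_n$, and its canonical bundle is the pull-back of that of $P_n$.

\begin{stmt}{Lemma}\label{lem:gauge}
The form $\omega_{P/B}\wedge da$ extends to a trivialization of the canonical bundle of $\mc_n$.
\end{stmt}

\begin{proof}
The determinant of the tangent complex $R\Gamma(\cc)[1]$ is
$$
\det R\Gamma((\End V)(1))\otimes\det R\Gamma(\End V)^{-1}\simeq\det(\End V|_\infty),
$$
which is trivial. Choose a trivialization of the canonical bundle. Its ratio to $\omega_{P/B}\wedge da$ is an invertible function on $P_n$. Over $B^{\rm sm}$ this function comes from the base. The resulting rational function on $B$ has neither zeros nor poles on $B^{\rm red}$, because $P_n\to B^{\rm red}$ is smooth and surjective.

The complement of $B^{\rm red}$ has codimension at least two. Indeed, $\dim B=b(d)$, where $b(e)=e(e+3)/2$. The polynomials with a repeated factor of degree $e\geq1$ form a family of dimension at most $b(e)+b(d-2e)\leq b(d)-b(e)\leq b(d)-2$. So the ratio is a constant in $k^\times$.
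\end{proof}

\section{Semistable models of a line bundle}\label{sec:models}

\para{Models. ---} Let $R=k[[t]]$ and $K=k((t))$. Fix a parameter $\xi$, and put $n=|\xi|$. Let $a\in a_0+tB(R)$ be a point of $B^{\rm sm}(K)$. The plane curve $Y_a$ over $K$ is smooth, hence geometrically integral. Let $L$ be a line bundle on it with $\chi(L)=n$. It corresponds to a pair $(V,\phi)$ on $\PP^1_K$.

A \emph{model} of $L$ is an extension of $V$ to a vector bundle on $\PP^1_R$ to which $\phi$ extends. We view it as a sheaf $\gc$ on $S_R$. Its special fibre $\bar\gc=\gc/t\gc$ is pure, with cycle $D$ and $\theta(\bar\gc)=0$. We call $\gc$ \emph{semistable} if $\bar\gc$ is $\xi$-semistable.

Reflexive sheaves on the regular surface $\PP^1_R$ are locally free. So models correspond to the $\phi$-stable lattices in the generic fibre of $V$, over the local ring of $\PP^1_R$ at the generic point of $\PP^1_k$. This has the following consequences.
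\begin{itemize}
\item Models exist, since $Q_a$ has integral coefficients. Any two are commensurable.
\item The intersection of two models $\gc,\gc'$ is a model. Their sum is contained in a model $\gc\vee\gc'$, with quotient of finite length.
\item The models between $t\gc$ and $\gc$ correspond to the subsheaves of $\bar\gc$ with pure quotient.
\end{itemize}

Extend $\theta$ additively to the sheaves on $S_R$ supported in $D$, using lengths over $R$. Fix a model $\gc^\circ$. For any model $\gc$, put
$$
\Theta(\gc)=\theta(\gc/t^j\gc^\circ)\qquad(j\gg0).
$$
This is independent of $j$. We have $\Theta(\gc)-\Theta(\gc')=\theta(\gc/\gc')$ if $\gc'\subset\gc$. In particular $\Theta(t\gc)=\Theta(\gc)$.

\begin{stmt}{Lemma}\label{lem:max}
A model is semistable if and only if it maximizes $\Theta$. The intersection of two semistable models is semistable. If $\gc$ is semistable, the semistable models between $t\gc$ and $\gc$ correspond to the subsheaves $G'\subset\bar\gc$ with $\theta(G')=0$.
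\end{stmt}

\begin{proof}
An extremal subsheaf of $\bar\gc$ has pure quotient. It therefore defines a model on which $\Theta$ takes the value $\Theta(\gc)+I(\bar\gc)$. So a model which maximizes $\Theta$ is semistable. Conversely, let $\gc$ be semistable and let $\gc'$ be any model. After scaling, $\gc'\subset\gc$. The graded pieces of the $t$-adic filtration of $\gc/\gc'$ are quotients of $\bar\gc$. So $\theta(\gc/\gc')\geq0$.

The second assertion follows from
$$
\Theta(\gc\cap\gc')+\Theta(\gc\vee\gc')\geq\Theta(\gc)+\Theta(\gc').
$$
The third follows from the first.
\end{proof}

\para{Existence. ---} The following argument is Langton's \cite{Langton}. It was adapted to Higgs bundles in \cite{Nitsure}, and a version for $\xi$-stability with reduced spectral curves is in \cite{CL}. We include the proof because here $D$ may be non-reduced and $\xi$ is given on the special fibre only.

\begin{stmt}{Proposition}\label{prop:langton}
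The line bundle $L$ has a semistable model.
\end{stmt}

\begin{proof}
Suppose not, and start from any model $\gc_0$. Given $\gc_j$, let $G'_j\subset\bar\gc_j$ be the largest extremal subsheaf, and put $T_j=\bar\gc_j/G'_j$. Both are non-zero and pure, and $\theta<0$ on the non-zero subsheaves of $T_j$. Let $\gc_{j+1}$ be the kernel of $\gc_j\to T_j$. There is an exact sequence
$$
0\longrightarrow T_j\overset{t}{\longrightarrow}\bar\gc_{j+1}\longrightarrow G'_j\longrightarrow0.
$$
It shows that $I(\bar\gc_{j+1})\leq I(\bar\gc_j)$, and that in case of equality $G'_{j+1}\to G'_j$ is injective.

The numbers $I(\bar\gc_j)$ are positive and have bounded denominators, so they are eventually constant. From then on the cycles $[G'_j]$ decrease, so they too are eventually constant. Since $\theta(G'_j)=I(\bar\gc_j)$, the maps $G'_{j+1}\to G'_j$ are then isomorphisms. After renumbering, this holds for all $j\geq0$. Hence multiplication by $t$ induces isomorphisms
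$$
T_j=\gc_j/\gc_{j+1}\overset{\sim}{\longrightarrow}\gc_{j+1}/\gc_{j+2}=T_{j+1}.
$$
It follows that $\gc_i=t^i\gc_0+\gc_j$ for $i\leq j$. By the local criterion of flatness, $\gc_0/\gc_j$ is flat over $R/(t^j)$. These quotients form a compatible system of points of the Quot scheme of $\gc_0$. So they come from an $R$-flat quotient of $\gc_0$ with special fibre $T_0$. Its generic fibre is a quotient of $L$ whose cycle has degree strictly between $0$ and $d$. This is impossible on the integral curve $Y_a$.
\end{proof}

\para{The sum of the weights. ---} Let $\mathcal S$ be the set of semistable models of $L$. The group $t^\ZZ$ acts freely on it. The finiteness assumed in the next statement will be checked in \S\ref{S:fibres}.

\begin{stmt}{Proposition}\label{prop:euler}
If $\mathcal S/t^\ZZ$ is finite, then
$$
\sum_{\gc\in\mathcal S/t^\ZZ}\eps(\bar\gc)=1.
$$
\end{stmt}

\begin{proof}
Call \emph{simplex} a non-empty totally ordered subset of $\mathcal S$ which is stable under $t^\ZZ$. Its \emph{length} $l$ is its number of orbits. By Lemma \ref{lem:max}, the chains of length $l$ in the definition of $\eps(\bar\gc)$ correspond to the simplices of length $l$ containing $\gc$. Each simplex occurs $l$ times in our sum. So the sum equals $\sum(-1)^{l-1}$, taken over all simplices. This is the Euler characteristic of a subcomplex of a Bruhat--Tits building, which we compute by the usual contraction towards a vertex.

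By Proposition \ref{prop:langton}, we can fix $\gc_0\in\mathcal S$. Each orbit contains exactly one \emph{normalized} model, that is, one contained in $\gc_0$ but not in $t\gc_0$. Let $\gc$ be the smallest normalized member of a simplex. Since $t^{-1}\gc\not\subset\gc_0$, the other normalized members lie in
$$
\mathcal S(\gc)=\{\gc'\in\mathcal S\ :\ \gc\subsetneq\gc'\subset\gc_0\cap t^{-1}\gc\}.
$$
Conversely, every totally ordered subset of $\mathcal S(\gc)$, including the empty one, arises in this way from a unique simplex.

If $\gc=\gc_0$, then $\mathcal S(\gc)$ is empty and $\gc$ contributes $1$. Otherwise $\gc_0\cap t^{-1}\gc$ strictly contains $\gc$, because $\gc_0/\gc$ is non-zero and killed by a power of $t$. By Lemma \ref{lem:max} it is the largest element of $\mathcal S(\gc)$. Adding or removing this element is a sign-reversing involution, so $\gc$ contributes $0$.
\end{proof}

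\section{Counting by integration}\label{sec:count}

\para{The integral formula. ---} A volume form on a smooth $K$-variety defines a measure on its $K$-points \cite{Weil}. We normalize by $\vol(R)=1$. For $a\in B^{\rm sm}(K)$, let $\Pic_n(Y_a)$ be the set of isomorphism classes of line bundles of Euler characteristic $n$ on the $K$-curve $Y_a$. It is a subset of the set of $K$-points of the fibre $P_{n,a}$, and we measure it by $\omega_{P/B}$.

Let $\lambda$ be the linear form of Proposition \ref{prop:form}, and let $\psi$ be a non-trivial additive character of $k$. Define a function $\Psi$ on $a_0+tB(R)$ by
$$
\Psi(a)=\psi(\lambda(b))\qquad\text{if }a\equiv a_0+tb\pmod{t^2},\quad b\in B(k).
$$
It does not depend on $\xi$.

\begin{stmt}{Theorem}\label{thm:integral}
For every parameter $\xi$ with $|\xi|=n$,
$$
J^\xi(\gamma)=q^{d^2+1}\int_{(a_0+tB(R))\cap B^{\rm sm}(K)}\Psi(a)\,\vol(\Pic_n(Y_a))\,|da|.
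$$
\end{stmt}

The proof occupies \S\S\ref{S:frame}--\ref{S:fibres}. It consists in computing one integral in two ways.

\para{Framed sheaves. ---}\label{S:frame} Twisting by $\oc(j)$ changes neither side of the formula. By boundedness, we may therefore assume that $\rho_*G$ is globally generated for all $\xi$-semistable $G$ with cycle $D$.

Let $U$ classify the objects $(V,\phi)$ of $\mc_n$ with $V$ globally generated, together with a basis of $H^0(V)$. It is a separated $k$-scheme of finite type (cf.\ \cite{Nitsure}), and a $\GL_n$-torsor over an open substack of $\mc_n$. So it is smooth of dimension $d^2+n^2$. Lemma \ref{lem:gauge} and an invariant volume form on $\GL_n$ give a nowhere vanishing volume form $\omega$ on $U$, defined over $k$. For the measure $|\omega|$, every fibre of $U(R)\to U(R/t^2)$ has volume $q^{-2\dim U}$.

Let $\Omega\subset U(R)$ be the compact open set of points whose special fibre is $\xi$-semistable with cycle $D$. The weight $\eps$ of the special fibre is a locally constant function on $\Omega$. Put
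$$
\mathcal I=\int_\Omega\eps\cdot(\Psi\circ h)\,|\omega|.
$$

\para{Reduction modulo $t^2$. ---} A point of $U(R/t^2)$ is a point $u\in U(k)$ together with a tangent vector $v$ at $u$. Write $G_u$ for the sheaf underlying $u$. Then
$$
\mathcal I=q^{-2\dim U}\sum_u\eps(G_u)\sum_{v\in T_uU}\psi(\lambda(dh(v))),
$$
where $u$ runs over the points such that $G_u$ is $\xi$-semistable with cycle $D$. The map $T_uU\to\HH^1(\cc)$ is surjective. By Proposition \ref{prop:form}, the inner sum is therefore $q^{\dim U}$ if $c(G_u)=0$, and $0$ otherwise. Each sheaf $G$ occurs $|\GL_n(k)|/|\Aut G|$ times. Proposition \ref{prop:plane} now gives
\begin{equation}\label{eq:first}
\mathcal I=q^{-d^2-n^2}\,|\PGL_n(k)|\,J^\xi(\gamma).
\end{equation}

\para{Integration along the Hitchin fibres. ---}\label{S:fibres} Let $U^{\rm sm}$ be the inverse image of $B^{\rm sm}$ in $U$. By Lemma \ref{lem:dense}, the complement of $U^{\rm sm}(K)$ in $\Omega$ has measure zero. The morphism $U^{\rm sm}\to P_n$ is a $\PGL_n$-torsor over its open image. On $U^{\rm sm}$, the form $\omega$ is the product of $\omega_{P/B}\wedge da$ and of an invariant volume form on $\PGL_n$ defined over $k$.

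Let $a\in(a_0+tB(R))\cap B^{\rm sm}(K)$. By Proposition \ref{prop:langton}, the image of $\Omega\cap h^{-1}(a)$ in $P_{n,a}(K)$ is exactly $\Pic_n(Y_a)$. In particular this set is compact and open.

Let $L\in\Pic_n(Y_a)$. The fibre of $U^{\rm sm}(K)$ over $L$ is closed in $U(K)$, and it is a principal homogeneous space under $\PGL_n(K)$. Its intersection with $\Omega$ is compact, so it consists of finitely many orbits of the open subgroup $\PGL_n(R)$. These orbits correspond to the isomorphism classes of semistable models of $L$. Since $\Aut L=K^\times$, they correspond to the elements of $\mathcal S/t^\ZZ$, which is therefore finite. Each orbit has volume $q^{1-n^2}|\PGL_n(k)|$. By Proposition \ref{prop:euler}, this number is also the integral of $\eps$ over the fibre of $\Omega$ above $L$.

Fubini's theorem for the submersions $U^{\rm sm}(K)\to P_n(K)$ and $P_n(K)\to B(K)$, over $B^{\rm sm}(K)$, yields
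$$
\mathcal I=q^{1-n^2}\,|\PGL_n(k)|\int\Psi(a)\,\vol(\Pic_n(Y_a))\,|da|.
$$
Comparison with (\ref{eq:first}) proves Theorem \ref{thm:integral}.\hfill$\square$

\para{Proof of Theorem \ref{thm:main}. ---}\label{S:end} By Theorem \ref{thm:integral}, it remains to prove the following lemma.

\begin{stmt}{Lemma}
Let $a\in(a_0+tB(R))\cap B^{\rm sm}(K)$. The volume of $\Pic_n(Y_a)$ depends on $n$ only through $\gcd(n,\dv(\gamma))$.
\end{stmt}

\begin{proof}
The non-empty sets $\Pic_n(Y_a)$ are translates of each other, so they have the same volume. Let $\delta\ZZ$, with $\delta>0$, be the group of degrees of line bundles on $Y_a$. Then $\Pic_n(Y_a)$ is non-empty if and only if $\delta$ divides $n+g-1$.

The canonical bundle shows that $\delta$ divides $2g-2$. If $\delta$ divides $g-1$, our condition reads $\gcd(n,\delta)=\delta$. Otherwise $\delta$ is even and $g-1\equiv\delta/2$ modulo $\delta$, and the condition reads $\gcd(n,\delta)=\delta/2$. In both cases it depends only on $\gcd(n,\delta)$.

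It remains to see that $\delta$ divides each $m_ie_i$. Let $s$ be a closed smooth point of $D_{\rm red}$ on the $k$-component containing $D_i$. Choose a function near $s$ which restricts to a uniformizer of $D_{\rm red}$ at $s$. On the spectral curve over $R$, its zero scheme is flat and quasi-finite over $R$ at $s$. Since $R$ is henselian, its localization at $s$ is finite over $R$, of degree $m_i[k(s):k]$. The generic fibre is a divisor of that degree on $Y_a$. By Weil's estimates, the gcd of the degrees $[k(s):k]$ of such points is $e_i$. So $\delta$ divides $m_ie_i$.
\end{proof}

\section{Hodge--Deligne polynomials}\label{sec:complex}

\para{The complex theorem. ---} Let $X$ be a smooth complex threefold, open in a smooth projective variety $\bar X$. For a cycle $\gamma$ on $X$ and a parameter $\xi$, we use the stacks (\ref{eq:chains}) to define
\begin{equation}\label{eq:E}
\mathcal J^\xi(\gamma)=(xy-1)\sum_l\frac{(-1)^{l-1}}{l}\,\frac{E(Z_l)}{E(\GL_M)}\ \in\mathbb Q(x,y).
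\end{equation}
Let $\beta$ be a numerical class of curves on $\bar X$, and let $H$ be an ample divisor on $\bar X$. We define $\mathcal J_H(\beta,n)$ by the same formula, using all $H$-semistable sheaves supported in $X$, of class $\beta$ and Euler characteristic $n$. Let $\dv(\beta)$ be the gcd of the numbers $L\cdot\beta$ for $L\in\Pic(\bar X)$.

For a projective Calabi--Yau threefold, the limits of these functions as $x=y$ tends to $1$ are the Euler characteristic invariants of \cite{TodaSurvey} and \cite{TodaII}, \S4.5, attached to a cycle or summed over a numerical class.

\begin{stmt}{Theorem}\label{thm:complex}
\begin{enumerate}
\item If $\omega_X|_{\Gamma'}$ is trivial, then $\mathcal J^\xi(\gamma)$ depends on $\xi$ only through $\gcd(|\xi|,\dv(\gamma))$.
\item If $\omega_X$ is trivial, then $\mathcal J_H(\beta,n)$ depends on $(H,n)$ only through $\gcd(n,\dv(\beta))$.
\end{enumerate}
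\end{stmt}

\begin{proof}
We use the following theorem of Katz \cite{Katz}. Let $A\subset\CC$ be a finitely generated subring, and consider an integral linear combination of separated $A$-schemes of finite type. If its number of $k$-points is zero for every homomorphism from $A$ to a finite field $k$, then its Hodge--Deligne polynomial over $\CC$ is zero.

We prove assertion 2 for two pairs $(H,n)$ and $(H',n')$ with the same gcd. Choose line bundles $L_1,\dots,L_s$ which generate $\Pic(\bar X)$ modulo numerical equivalence. We include among them $H$, $H'$ and a very ample bundle, for which $\beta$ has degree $d$. Spread out $X\subset\bar X$, these bundles and the trivialization of $\omega_X$ over a ring $A$ in which all primes $\leq d(d-1)/2$ are invertible. By \cite{Langer}, the schemes $Z_l$ for both pairs are defined over $A$, the class $\beta$ being specified by the numbers $L_j\cdot\beta$.

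Over a finite field $k$, the point count corresponding to $\mathcal J_H(\beta,n)$ is $\sum_\gamma J^\xi(\gamma)$. Here $\gamma$ runs over the cycles of class $\beta$ defined over $k$, and $\xi_i=n(H\cdot C_i)/(H\cdot\beta)$. The degree of $L_j$ is constant on each Galois orbit of curves, so $\dv(\gamma)$ divides $\dv(\beta)$. By Theorem \ref{thm:main}, the sums for $(H,n)$ and $(H',n')$ agree term by term. We clear the denominators in (\ref{eq:E}) and apply Katz's theorem.

For assertion 1, we spread out in the same way the curves $C_i$, the schemes $\Gamma$ and $\Gamma'$, the trivialization of $\omega_X|_{\Gamma'}$, and the line bundles on $\Gamma$ used in \S\ref{S:finite}. After localizing $A$, the fibres of the $C_i$ are distinct and geometrically integral, and the formation of $\Gamma$ and $\Gamma'$ commutes with passage to fibres. Theorem \ref{thm:main} then applies to every fibre over a finite field.
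\end{proof}

If $n$ is prime to $H\cdot\beta$, only $\fc_1$ can be non-empty, and it is a trivial $\mathbb G_m$-gerbe over the fine moduli space. So $\mathcal J_H(\beta,n)=E(M_H(\beta,n))$, and Theorem \ref{thm:intro} follows from assertion 2. In the same way, assertion 1 gives the complex case of Corollary \ref{cor:jac}.

\para{Examples. ---}\label{S:examples} The following three examples show the limits of the results.

\emph{The dependence on the gcd is real.} Let $X$ be the total space of $\oc(-1)^{\oplus2}$ over $C=\PP^1$, and let $\gamma=2C$. The semistable sheaves are the $\oc_C(j)^{\oplus2}$. So $J^\xi(\gamma)=0$ if $|\xi|$ is odd. If $|\xi|$ is even, then
$$
J^\xi(\gamma)=\frac{q-1}{|\GL_2(k)|}\Big(1-\frac{q+1}{2}\Big)=-\frac1{2q(q+1)}.
$$

\emph{Some condition on $\omega_X$ is needed for non-reduced cycles.} Let $C$ be a smooth complex projective curve of genus at least two, and let $X$ be the total space of a sum of two line bundles of negative degree on $C$. The stable sheaves with cycle $5C$ are the stable vector bundles of rank $5$ on $C$. Their moduli spaces in degrees $1$ and $2$ are smooth and projective, with different Betti numbers \cite{HN}.

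\emph{Corollary \ref{cor:jac} fails in dimension four.} Let $C\subset\PP^4$ be the union of four lines through a point $o$ which span $\PP^4$. A pure sheaf with cycle $C$ consists of the sections of some $\bigoplus\oc_{C_i}(b_i)$ whose value at $o$ lies in a subspace $W\subset k^4$ contained in no coordinate hyperplane. It is $\xi$-stable if and only if
$$
\dim W=\sum_{i=1}^4(\xi_i-b_i),\qquad \dim(W\cap k^I)<\sum_{i\in I}(\xi_i-b_i)\quad\text{for }\emptyset\neq I\subsetneq\{1,2,3,4\}.
$$
These conditions force $0<\xi_i-b_i<1$. For $\xi=(\frac14,\frac14,\frac14,\frac14)$, the space $W$ is a line, and there is one stable sheaf up to isomorphism. For $\xi=(\frac25,\frac25,\frac25,\frac45)$, the space $W$ is a plane. The four coordinates then define points $p_1,\dots,p_4$ of a projective line, and this configuration determines the sheaf. Stability means that $p_1,p_2,p_3$ differ from $p_4$ and are not all equal. There are $q+1$ such configurations up to $\PGL_2(k)$. Both parameters are in general position, so $C$ has fine compactified Jacobians with $1$ and with $q+1$ points.

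\end{document}
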